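\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nr}{\mathrm{nr}}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\quad\itshape}{\par\medskip}

\title{Wild Symbols on $C\times\cdots\times C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a curve $C$ over a $p$-adic field or a number field $F$, we study the
deepest piece $T^r_F(C)$ of the Albanese kernel of $C^r$. It is invisible
to \'etale cohomology once $r$ exceeds the cohomological dimension of $F$.
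We prove that if wild inertia acts on the reduction of $C$ with a fixed
point of break $m$, then, after a finite extension, $T^r_F(C)/p\neq0$ for
all $r<m$, and no tame base change removes these classes. For $r$ in a
slightly smaller range the group is infinite over the maximal unramified
extension. On twisted Fermat curves over $\Q$ we obtain explicit such
classes, of any prescribed order and depth. For these curves the bound
$r<m$ is sharp for the classes supported on cusps, and in several ranges
of $r$ the rank of the cuspidal group is shown to be a transcendental
Betti number of a Fermat hypersurface.
\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be a smooth, projective, geometrically connected curve over a
field $F$ of characteristic zero, with a rational point $O$ and Jacobian
$J$. Rational points $P_1,\dots,P_r$ of $C$ define a zero-cycle
\[
\langle P_1,\dots,P_r\rangle:=(P_1-O)\times\cdots\times(P_r-O)\ \in\ \CH_0(C^r).
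\]
These {\it symbols}, together with the norms of symbols from finite
extensions, generate a direct summand $T^r_F(C)$ of $\CH_0(C^r)$. For
$r=2$ it is the Albanese kernel of $C\times C$, and for larger $r$ it is
the last step of the natural filtration on the Albanese kernel of $C^r$.
Kummer theory and the cup product give the {\it Galois symbol map}
\[
s_n:\ T^r_F(C)/n\ \longrightarrow\ H^r(F,J[n]^{\otimes r}).
\]

Kato and Somekawa conjectured that $s_n$ is injective (\cite{So}). In
particular, $T^r_F(C)$ should be divisible when $r$ exceeds the
cohomological dimension of $F$, as the Milnor group $K^M_r(F)$ is. For
$p$-adic $F$, Murre and Ramakrishnan proved the injectivity of $s_p$ on
the square of an ordinary elliptic curve, with $p$ odd (\cite{MR}).
Raskind and Spiess proved the divisibility for $r\ge3$ when $J$ has split
semi-ordinary reduction (\cite{RS}). See also \cite{Y}, \cite{H1} and
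\cite{GL}.

We show here that wild monodromy changes the picture completely. It
produces non-divisible classes at a depth which is governed by a
ramification break, and not by the cohomological dimension. An algebraic
extension of a $p$-adic field will be called {\it tame} if all its finite
subextensions have ramification index prime to $p$.

Our first result is explicit and global. Let $m,n\ge2$ be coprime, and let
$C$ be the smooth projective model of
\[
x^m+ay^n=1. \tag{0.1}
\]
It has a single point $O$ at infinity, and {\it cusps} $P_\zeta=(\zeta,0)$
for $\zeta\in\mu_m$. Put $z_r=\langle P_1,\dots,P_1\rangle$, where
$P_1=(1,0)$ is repeated $r$ times. If $\mu_m\subset F$, let
$\Sigma^r_F\subset T^r_F(C)$ be generated by the symbols of cusps. For
$r\ge2$, let $\tau(m,r)$ be the {\it transcendental Betti number} of the
Fermat hypersurface $X_0^m+\dots+X_r^m=0$, that is, the dimension of the
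smallest rational Hodge substructure of $H^{r-1}$ containing $H^{r-1,0}$.

\begin{stmt}{Theorem A}
Let $a\in\Q^*$, and suppose that $\ord_p(a)$ is prime to $p$ for each
prime $p\mid n$. Let $r\ge2$.
\begin{enumerate}
\item[(a)] Suppose $p^\nu\mid n$ and $p^{\nu-1}r<m$, with $\nu\ge1$. For
every tame extension $F$ of $\Q_p$, there is a homomorphism
$T^r_F(C)\to\Z/p^\nu$ taking $z_r$ to $1$. If $rn\le m$, then $z_r$
generates a direct summand of order $n$ of $\CH_0(C^r)$ over $\Q$.
\item[(b)] If $\mu_m\subset F$ and $r\ge m$, then $\Sigma^r_F=0$.
\item[(c)] Let $n=p$ be prime and $F=\Q(\mu_m)$. The image of the map
\[
\Sigma^r_F\ \longrightarrow\ \bigoplus_{v\mid p}T^r_{F_v}(C)/p
\]
has $\F_p$-dimension at least $\tau(m,r)$. This map is injective, and
$\Sigma^r_F\simeq(\Z/p)^{\tau(m,r)}$, in each of the following cases:
$r=2$; $r=3$ with $m$ prime to $6$; and $r>m/2$.
\end{enumerate}
\end{stmt}

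Thus, for the curve $x^m+py^p=1$ over $\Q(\mu_m)$, the cycle $z_r$ is
non-zero if and only if $r<m$. The proof of (a) works over every $p$-adic
field, and gives:

\begin{stmt}{Corollary B}
Let $F$ be any $p$-adic field and $r\ge3$. There are a curve $C/F$, whose
Jacobian has potentially good reduction, and a class $z\in T^r_F(C)$ of
order $p$, with the following properties over every tame extension of $F$.
The class $z$ is not divisible by $p$, but its Galois symbols and its
\'etale cycle classes modulo all integers vanish, and it is orthogonal to
$\Br(C^r)$. For $r=2$ the same holds over every tame extension of the
maximal unramified extension $F^{\nr}$.
\end{stmt}

The smallest example is the elliptic curve $E:\ y^2=x^3+8$, which is (0.1)
with $(m,n,a)=(3,2,2)$. If $P$ is its rational point of order $2$, then
$\langle P,P\rangle$ is not divisible by $2$ over $\Q_2^{\nr}$. So $s_2$
fails to be injective on $E\times E$ over some finite unramified
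extension of $\Q_2$.

Our second result shows that the phenomenon is general. Let $C$ be any
curve over a $p$-adic field $F$, let $F'/F$ be a finite Galois extension,
and let $\sigma$ be an element of order $p$ in its inertia group. Let
$\cC'$ be a normal projective model of $C_{F'}$ to which $\sigma$ extends,
for instance the stable model. A {\it wild fixed point of break $m$} is a
smooth point of the geometric special fibre, fixed by $\sigma$, at which
$\sigma(t)-t$ vanishes to order exactly $m+1$, for a local parameter $t$.

\begin{stmt}{Theorem C}
Suppose that $C$ has a wild fixed point of break $m\ge2$. Then there is a
finite extension $L/F$, with $C(L)\ne\emptyset$, such that the following
hold:
\begin{enumerate}
\item[(a)] For $1\le r<m$, the group $T^r_L(C)$ contains a symbol which is
not divisible by $p$ over any tame extension of $L$.
\item[(b)] For $1\le r<p\lfloor m/p\rfloor$, the group $T^r_{L^{\nr}}(C)/p$
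is infinite.
\end{enumerate}
\end{stmt}

Note that $L^{\nr}$ has cohomological dimension one, so that for $r\ge2$
the infinite group in (b) is the kernel of $s_p$.

In degree $r=2$ the Kato--Somekawa conjecture was already known to fail.
Spiess and Yamazaki found a counterexample for a torus over a
two-dimensional local field (\cite{SY}). Very recently Hiranouchi found
one on $E\times E$, for certain $E$ with good supersingular reduction and
rational $p^2$-torsion (\cite{H2}). He compares the images of $s_p$ and
$s_{p^2}$. This cannot be done in our situation, where all the targets are
zero, and we construct new invariants of zero-cycles instead. There is
also an elementary obstruction, coming from non-split tori, which
disappears after an unramified extension; we explain it in section 7. For
other failures of the cycle map over local fields, see \cite{PS} and
\cite{EW}. The latter paper makes systematic use of the special fibre to
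detect zero-cycles, as we shall do.

The invariant behind Theorem A is easy to describe when $n=p$. To a closed
point with residue field $L$ we attach
\[
\Tr_{L/F}\Big(\frac1{x_1\cdots x_r}\Big)\ \bmod\ \fm_F
\]
if all $|x_j|\ge1$, and $0$ otherwise. The point is that this {\it
truncated trace} respects rational equivalence when $r<m$. The invariant
behind Theorem C is a norm residue symbol, truncated in a similar way.

We should say what is not proved here. The Albanese kernel is expected to
be finite over a number field, and to be the sum of a finite and a
divisible group over a $p$-adic field (\cite{CT}, \cite{RS}). We do not
settle these conjectures, and our results are consistent with them. Our
upper bounds concern only the cuspidal subgroup.

Section 1 collects preliminaries. The key Proposition D, on the truncated
trace, is proved in section 2. The relations among cuspidal symbols are
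found in section 3 (Proposition E), and Theorem A and Corollary B follow
in section 4. Theorem C is proved in sections 5 and 6, via Propositions F
and G and a lemma given in the Appendix.

\section{Preliminaries on Symbols}

\subsection{The group $T^r_F(C)$}
We define $T^r_F(C)$ to be the intersection of the kernels of the $r$
projections $\CH_0(C^r)\to\CH_0(C^{r-1})$. Let $\epsilon_j:C^r\to C^r$
replace the $j$-th coordinate by $O$. Then $T^r_F(C)$ is the image of the
idempotent
\[
\rho=\prod_{j=1}^r(1-\epsilon_{j*}),
\]
and $\rho(P_1,\dots,P_r)=\langle P_1,\dots,P_r\rangle$. By \cite{RS},
Theorem 2.2 and Corollary 2.4.1, $T^r_F(C)$ is isomorphic to Somekawa's
group $K(F;J,\dots,J)$, with $\langle P_1,\dots,P_r\rangle$ corresponding
to $\{P_1-O,\dots,P_r-O\}$. Over an infinite algebraic extension, these
groups are the direct limits of their values over the finite
subextensions.

\subsection{Comparison with the cycle class map}

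\begin{stmt}{Lemma 1.2.1}
If $F$ has cohomological dimension less than $r$, then every
$z\in T^r_F(C)$ has trivial class in $H^{2r}(C^r,\mu_N^{\otimes r})$ for
all $N$, and is orthogonal to $\Br(C^r)$.
\end{stmt}

\begin{proof}
The idempotent $\rho$ acts on the Hochschild--Serre spectral sequence,
compatibly with cycle classes. Push-forward by a constant map is the
identity on $H^2(C_{\bar F})$. For $b>r$, each K\"unneth component of
$H^b(C^r_{\bar F})$ has a factor $H^2(C_{\bar F})$, and is therefore
killed by $\rho$. So the graded pieces of $\rho H^{2r}(C^r)$ are
subquotients of groups $H^{2r-b}(F,-)$ with $b\le r$, and these vanish.
The pairing with $\Br(C^r)[N]$ factors through the cycle class modulo $N$.
\end{proof}

\subsection{Reciprocity on arithmetic surfaces}
Rational equivalence on $C^r$ is generated by the images of divisors
$\Div(f)$, where $D$ is a smooth, projective, integral curve mapping to
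$C^r$ and $f\in F(D)^*$. Suppose that $F$ is a complete discretely valued
field. Then $D$ has a regular projective model $\cD$ over $\cO_F$. After
blowing up closed points, any finite set of rational maps from $\cD$ to
projective $\cO_F$-schemes become morphisms (\cite{Li}). A prime divisor
$\Gamma$ of $\cD$ is either {\it vertical}, or {\it horizontal}, that is,
the closure of a closed point of $D$. A horizontal $\Gamma$ contains
exactly one closed point of $\cD$. We shall use two reciprocity laws.

\medskip
\noindent{\bf (R1)} (\cite{K1}, Proposition 1.) For $g,f\in F(D)^*$, let
$\partial_\Gamma\{g,f\}\in\kappa(\Gamma)^*$ be the tame symbol, that is,
the restriction to $\Gamma$ of
$(-1)^{\ord_\Gamma g\,\ord_\Gamma f}g^{\ord_\Gamma f}/f^{\ord_\Gamma g}$.
Then
\[
\sum_\Gamma\Div(\partial_\Gamma\{g,f\})=0
\]
as a zero-cycle on $\cD$. Each divisor is taken on the normalization of
$\Gamma$ and pushed forward.

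\medskip
\noindent{\bf (R2)} (\cite{K2}, Proposition 1.7.) If $F$ is a $p$-adic
field, there is a complex
\[
H^3(F(D),\mu_p^{\otimes2})\xrightarrow{(\partial_\Gamma)}
\bigoplus_\Gamma\Br(\kappa(\Gamma))[p]\longrightarrow\bigoplus_P\Z/p,
\]
where $P$ runs over the closed points of $\cD$. The map $\partial_\Gamma$
factors through the henselization of $F(D)$ at $\Gamma$, and is the usual
residue when $\Gamma$ is horizontal. The second map is, up to sign, the
sum of the local invariants at the places of $\kappa(\Gamma)$ centred at
$P$.

\section{A key Proposition}

In this section $F$ is a $p$-adic field with normalized valuation $v$, and
$C$ is the curve (0.1), with $a\in F^*$. We fix $q=p^\nu>1$ dividing $n$,
and put $N=p^{\nu-1}$. We write $k=\bar\F_p$, and $[\alpha]\in W_\nu(k)$
for the Teichm\"uller representative of $\alpha\in k$.

Let $I=(i_1,\dots,i_r)$ be a tuple of positive integers, with sum $|I|$.
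Define a function $u_I:\pP^1(k)^r\to k$ by
\[
u_I(\xi_1,\dots,\xi_r)=
\begin{cases}
\prod_j\xi_j^{-i_j}&\text{if every }\xi_j\in k^*,\\
0&\text{otherwise.}
\end{cases}
\]
A point $Q\in C^r(\bar F)$ has coordinates $x_j(Q)\in\pP^1(\bar F)$. We
write $u_I(Q)$ for the value of $u_I$ at their reductions. For a
zero-cycle $Z$ on $C^r$, written over $\bar F$ as $\sum n_QQ$, put
\[
\theta_I(Z)=\sum_Qn_Q\,[u_I(Q)]\ \in\ W_\nu(k).
\]
For $\nu=1$ and $I=(1,\dots,1)$, this is the truncated trace of the
Introduction.

\begin{stmt}{Proposition D}
Suppose that $v(a)$ is prime to $p$ and that $N|I|<m$. Then $\theta_I$
induces a homomorphism $\CH_0(C^r)\to W_\nu(k)$.
\end{stmt}

We need two lemmas. The first is a standard fact about Witt vectors.

\begin{stmt}{Lemma 2.1}
Let $\alpha_i\in k$ and $n_i\in\Z$ be finitely many elements with
$\prod(1-\alpha_iT)^{n_i}\equiv1 \bmod T^{N+1}$. Then
$\sum n_i[\alpha_i]=0$ in $W_\nu(k)$.
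\end{stmt}

\begin{proof}
In $W(k)[[T]]$, write
$\prod(1-[\alpha_i]T)^{n_i}=\prod_{d\ge1}(1-b_dT^d)$. By hypothesis,
$p\mid b_d$ for $d\le N$. Apply $-T\frac{d}{dT}\log$ and compare the
coefficients of $T^N$. This gives
\[
\sum n_i[\alpha_i]^N=\sum_{d\mid N}d\,b_d^{N/d}.
\]
The term with $d=p^s$ has valuation at least $s+p^{\nu-1-s}\ge\nu$. The
left side is the image of $\sum n_i[\alpha_i]$ under a power of the
Frobenius automorphism of $W(k)$, whence the Lemma.
\end{proof}

The second lemma is an argument with a modulus, in the manner of
Rosenlicht and Serre (\cite{Se1}, chapter III).

\begin{stmt}{Lemma 2.2}
Let $\Gamma$ be a smooth, projective, connected curve over $k$, and let
$\xi_1,\dots,\xi_r,g\in k(\Gamma)^*$. Suppose that $g/(1-\xi_j^m)$ is a
$q$-th power for every non-constant $\xi_j$. If $N|I|<m$, then
\[
\sum_{P\in\Gamma(k)}\ord_P(g)\,\big[u_I(\xi_1(P),\dots,\xi_r(P))\big]=0
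\quad\text{in }W_\nu(k).
\]
\end{stmt}

\begin{proof}
Put $w=\prod\xi_j^{-i_j}$, and let $B$ be the finite set of points at
which some $\xi_j$ vanishes. Outside $B$, the function $w$ is regular and
its value is that of $u_I$. (If some $\xi_j$ has a pole, both are zero.)

For $P\in B$, let $c_P=\max_j\ord_P(\xi_j)>0$. Then
\[
\ord_P(w)\ge-|I|\,c_P. \tag{2.3}
\]
If the maximum is attained at $j$, then $\xi_j$ is not constant. So $g$ is
a $q$-th power times $1-\xi_j^m$, and $\ord_P(\xi_j^m)=mc_P$. Since $q$
kills $W_\nu(k)$, we are free to multiply $g$ by a $q$-th power. By weak
approximation, we may then assume that
\[
\ord_P(g-1)\ge m\,c_P\qquad\text{for all }P\in B. \tag{2.4}
\]
Now $\Div(g)=\sum n_PP$ avoids $B$, and we have to show that
$\sum n_P[w(P)]=0$. If $w$ is constant, this holds because $\sum n_P=0$.

Otherwise $w:\Gamma\to\pP^1$ is finite. Let $G\in k(w)$ be the norm of
$g$, and put $T=1/w$. Extend the $T$-adic valuation $v_T$ to an algebraic
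closure of $k(w)$. Each $k(w)$-embedding $\iota$ of $k(\Gamma)$ in this
closure determines a pole $P$ of $w$. We have $P\in B$, and by (2.3) and
(2.4),
\[
v_T(\iota(g)-1)=\frac{\ord_P(g-1)}{-\ord_P(w)}\ \ge\ \frac m{|I|}\ >\ N.
\]
As $G$ is a product of such conjugates $\iota(g)$, we get
$G\equiv1\bmod T^{N+1}$. On the other hand, $\Div(G)=w_*\Div(g)$. Since
$\sum n_P=0$ and $G$ takes the value $1$ at $T=0$, it follows that
$G=\prod(1-w(P)T)^{n_P}$. Lemma 2.1 finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition D]
We may replace $F$ by the completion of $F^{\nr}$. This changes neither
$v(a)$ nor $\theta_I$, and the residue field is now $k$.

Let $D\to C^r$ and $f\in F(D)^*$ be as in 1.3. If some $x_j$ is
identically $0$ or $\infty$ on $D$, then $u_I$ vanishes on $D(\bar F)$ and
there is nothing to prove. Otherwise, choose a regular model $\cD$ on which
every $x_j$ is a morphism to $\pP^1$. For a closed point $P$ of $\cD$, put
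\[
\Theta(P)=[u_I(x_1(P),\dots,x_r(P))],
\]
and extend $\Theta$ linearly to zero-cycles. Put
$t_\Gamma=\partial_\Gamma\{a,f\}$. By (R1),
\[
\sum_\Gamma\Theta(\Div t_\Gamma)=0. \tag{2.5}
\]

Suppose $\Gamma$ is the closure of a closed point $Q\in D$, specializing
to $P$. Then $t_\Gamma=a^{\ord_Qf}$. Since $F(Q)/F$ is totally ramified,
\[
\Div t_\Gamma=v(a)\,\ord_Q(f)\,[F(Q):F]\cdot P.
\]
All the geometric points of $Q$ specialize to $P$. So the horizontal terms
of (2.5) add up to $v(a)\,\theta_I(\Div f)$. As $v(a)$ is prime to $p$, it
remains to prove the following.

\medskip
\noindent{\bf Claim 2.6}\quad{\it $\Theta(\Div t_\Gamma)=0$ for every
vertical $\Gamma$.}
\medskip

If some $x_j$ is identically $0$ or $\infty$ on $\Gamma$, then $\Theta$
vanishes on the points of $\Gamma$. So assume that each $x_j$ restricts to
some $\xi_j\in k(\Gamma)^*$. If all the $\xi_j$ are constant, then
$\Theta$ is constant on $\Gamma$, and $\Div t_\Gamma$ has degree zero.

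In the remaining case, let $S\ne\emptyset$ be the set of $j$ with $\xi_j$
non-constant. For $j\in S$, the function $1-x_j^m=ay_j^n$ is a unit at the
generic point of $\Gamma$. Fix $l\in S$ and put $g=1-\xi_l^m$. For
$j\in S$, the function $y_l/y_j$ is then also a unit there, and
\[
\frac{g}{1-\xi_j^m}=\big((y_l/y_j)|_\Gamma\big)^n
\]
is a $q$-th power. By Lemma 2.2, applied to the normalization of $\Gamma$,
we have $\Theta(\Div g)=0$. Finally, $a=(1-x_l^m)y_l^{-n}$, so that
\[
t_\Gamma=g^{\ord_\Gamma f}\cdot\big(\partial_\Gamma\{y_l,f\}\big)^{-n}.
\]
Since $n$ kills $W_\nu(k)$, the Claim follows, and with it the
Proposition.
\end{proof}

\section{Vanishing of cuspidal symbols}

Let $C$ be the curve (0.1) over any field $F$ of characteristic zero. Over
$\bar F$ we have
\[
\Div(x-\zeta)=n(P_\zeta-O),\qquad
\Div(y)=\sum_{\eta\in\mu_m}P_\eta-mO. \tag{3.1}
\]
By the first formula, $n$ kills every symbol of $F$-rational cusps. In
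particular $nz_r=0$.

A tuple $I\in(\Z/m)^r$ is {\it zero-sum free} if $\sum_{j\in S}i_j\ne0$
for every non-empty $S\subset\{1,\dots,r\}$. Let $Z(m,r)$ be the number of
such tuples.

\begin{stmt}{Proposition E}
If $\mu_m\subset F$, then $\Sigma^r_F$ has order at most $n^{Z(m,r)}$. In
particular, it vanishes for $r\ge m$.
\end{stmt}

\begin{proof}
For $\zeta=(\zeta_j)\in\mu_m^r$, write
$\langle\zeta\rangle=\langle P_{\zeta_1},\dots,P_{\zeta_r}\rangle$ and
$\zeta^I=\prod\zeta_j^{i_j}$. For non-empty $S$ and $\eta\in\mu_m$, let
$\eta_S\zeta$ be obtained by multiplying the coordinates $\zeta_j$ with
$j\in S$ by $\eta$. Push $\Div(y)$ forward along the map
\[
C\to C^S,\qquad(x,y)\mapsto\big((\zeta_jx,y)\big)_{j\in S},
\]
and apply the idempotent $\rho$ of $C^S$, which kills $(O,\dots,O)$. Then
take the exterior product with the divisors $P_{\zeta_j}-O$ for
$j\notin S$. By (3.1) the result is the relation
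\[
\sum_{\eta\in\mu_m}\langle\eta_S\zeta\rangle=0. \tag{3.2}
\]

Let $\Lambda=(\Z/n)[X]/(\Phi_m(X))$, where $\Phi_m$ is the cyclotomic
polynomial. Let $\omega:\mu_m\to\Lambda^*$ send a generator to $X$. Put
\[
e_I=\sum_{\zeta\in\mu_m^r}\langle\zeta\rangle\otimes\omega(\zeta^I)\ \in\
\Sigma^r_F\otimes\Lambda.
\]
Since $m$ is invertible in $\Lambda$, the $e_I$ generate
$\Sigma^r_F\otimes\Lambda$ over $\Lambda$, by Fourier inversion. If
$\sum_{j\in S}i_j=0$, then $(\eta_S\zeta)^I=\zeta^I$, and (3.2) gives
\[
me_I=\sum_\zeta\sum_\eta\langle\eta_S\zeta\rangle\otimes\omega(\zeta^I)=0.
\]
So $\Sigma^r_F\otimes\Lambda$ is generated by $Z(m,r)$ elements. As
$\Lambda$ is free over $\Z/n$, the bound follows.

If $r\ge m$, two of the $r+1$ sums $0,\ i_1,\ i_1+i_2,\dots$ agree in
$\Z/m$. Hence $Z(m,r)=0$.
\end{proof}

\section{Non-trivial classes on twisted Fermat curves}

For $0\ne i\in\Z/m$, let $\lambda(i)\in\{1,\dots,m-1\}$ be its least
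positive residue. Call $I\in(\Z/m-\{0\})^r$ {\it small} if
\[
\sum_j\lambda(ti_j)<m\qquad\text{for some }t\in(\Z/m)^*.
\]
A small tuple is clearly zero-sum free.

The primitive cohomology of the Fermat hypersurface of degree $m$ in
$\pP^r$ is a sum of eigenlines. They are indexed by the tuples
$(i_0,\dots,i_r)$ of non-zero elements of $\Z/m$ with sum zero. The lines
of type $(r-1,0)$ are those with $\sum\lambda(i_j)=m$, and Galois
conjugation multiplies the index by a unit (\cite{Sh}). Hence $\tau(m,r)$
is the number of small tuples. This is the only description of $\tau(m,r)$
that we use.

\begin{stmt}{Lemma 4.1}
We have $Z(m,r)=\tau(m,r)$ if $r=2$, if $r=3$ and $m$ is prime to $6$, or
if $r>m/2$.
\end{stmt}

\begin{proof}
We must show that a zero-sum free $I$ is small. For $r>m/2$, this is
precisely the main theorem of Savchev and Chen (\cite{SC}).

In the other cases put $i_0=-\sum_{j\ge1}i_j\ne0$, and
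\[
h(t)=\frac1m\sum_{j=0}^r\lambda(ti_j)\in\{1,\dots,r\}.
\]
Then $h(t)+h(-t)=r+1$, and $I$ is small if and only if $h$ takes the value
$1$. This settles $r=2$. If $r=3$ and $I$ is not small, then $h(t)=2$ for
all units $t$. When $m$ is prime to $6$, this forces $(i_0,\dots,i_3)$ to
split into two pairs with sum zero (\cite{A}, Theorem A). One of these
pairs lies in $I$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $F$ be a finite tame extension of $\Q_p$, with $p\mid n$. The
valuation of $a$ in $F$ is prime to $p$, so Proposition D applies. Since
$x(O)=\infty$, the function $u_I$ vanishes at every point with a
coordinate equal to $O$. Therefore, for $F$-rational cusps,
\[
\theta_I\langle P_{\zeta_1},\dots,P_{\zeta_r}\rangle
=\prod_j[\bar\zeta_j]^{-i_j}. \tag{4.2}
\]

(a) Take $I=(1,\dots,1)$. Then $\theta_I(z_r)=1$. The maps $\theta_I$ are
compatible with extension of $F$, so they pass to infinite tame
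extensions. The module $\Z/p^\nu$ is injective over itself, so its
inclusion in $W_\nu(k)$ has a retraction. Composing $\theta_I$ with it
gives the required homomorphism.

If $rn\le m$, this applies to every prime power dividing $n$. We get a
homomorphism $\CH_0(C^r)\to\Z/n$ over $\Q$ taking $z_r$ to $1$. As
$nz_r=0$, the last assertion of (a) follows.

(b) is contained in Proposition E.

(c) Take $\nu=1$, and fix an embedding $F=\Q(\mu_m)\to\bar\Q_p$. The other
embeddings are obtained by composing with $\zeta\mapsto\zeta^t$. Each
embedding, together with a tuple of positive integers with sum less than
$m$, gives a homomorphism
\[
\bigoplus_{v\mid p}T^r_{F_v}(C)/p\longrightarrow k.
\]
By (4.2), every small $I$ arises in this way from a homomorphism taking
$\langle\zeta\rangle$ to $\bar\zeta^{-I}$ for all $\zeta\in\mu_m^r$. Since
$p\nmid m$, these are $\tau(m,r)$ distinct characters of $\mu_m^r$. So
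they are linearly independent over $k$.

If $V$ denotes the image of $\Sigma^r_F$, it follows that
\[
\tau(m,r)\le\dim_k\operatorname{Hom}(V,k)=\dim_{\F_p}V
\le\dim_{\F_p}\Sigma^r_F\le Z(m,r),
\]
the last inequality being Proposition E. Lemma 4.1 now gives the rest.
\end{proof}

\begin{proof}[Proof of Corollary B]
Take $n=p$, take $m>r$ prime to $p$, and let $a$ be a uniformizer of $F$.
Put $z=z_r$. Then $pz=0$. By Proposition D and (4.2), $z$ is not divisible
by $p$ over any tame extension of $F$.

Geometrically, $J$ is a quotient of a Fermat Jacobian. So it has complex
multiplication, and hence potentially good reduction (\cite{ST}).
Algebraic extensions of $F$ have cohomological dimension at most $2$, and
those of $F^{\nr}$ at most $1$. So the Galois symbols have zero target,
and Lemma 1.2.1 gives the other assertions.
\end{proof}

\medskip
\noindent{\bf Remark 4.3}\quad
The same phenomenon occurs on the abelian variety $J$ itself. Following
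Gazaki (\cite{G}), the rule $x\mapsto\{x,\dots,x\}$ defines a homomorphism
$\CH_0(J)\to K(F;J,\dots,J)$. It takes the Pontryagin power
$([P_1-O]-[0])^{*r}$ to
\[
\sum_{i=0}^r(-1)^{r-i}\binom ri\,i^r\,z_r=r!\,z_r.
\]
So, in the setting of Corollary B, this Pontryagin power is not divisible
by $p$ in $\CH_0(J)$ when $r<p$.

\section{Truncated norm residue symbols}

We turn to Theorem C. Replacing $F$ by a finite unramified extension of
the fixed field of $\sigma$, we may assume the following. The extension
$F'/F$ is totally ramified of degree $p$, with group
$\langle\sigma\rangle$, and the wild fixed point $P'$ is rational over the
residue field. From now on $k$ denotes this finite field.

Let $\cC=\cC'/\langle\sigma\rangle$, a normal projective model of $C$ over
$\cO_F$, and let $P$ be the image of $P'$. Choose $t\in\cO_{\cC',P'}$
lifting a local parameter of the special fibre, and put
\[
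s=\prod_{i=0}^{p-1}\sigma^i(t)\ \in\ \cO_{\cC,P}.
\]
Let $\psi\in H^1(F,\Z/p)$ be a character cutting out $F'$. For a finite
extension $L/F$, let $\psi_L:L^*\to\Z/p$ send $u$ to the invariant of the
cyclic algebra $(\psi,u)$ over $L$.

Let $L/F$ be finite, and let $c,s_0\in\fm_L$. For a closed point
$x=(x_1,\dots,x_r)$ of $C^r_L$, put
\[
\chi_c(x)=\psi_{L(x)}\Big(1-c\prod_j\big(s(x_j)-s_0\big)\Big)
\]
if every $x_j$ specializes to $P$, and $\chi_c(x)=0$ otherwise.

\begin{stmt}{Proposition F}
The function $\chi_c$ induces a homomorphism $\CH_0(C^r_L)\to\Z/p$.
\end{stmt}

\begin{proof}
Let $D\to C^r_L$ and $f$ be as in 1.3, and choose a regular model $\cD$
over $\cO_L$ which maps to $\cC^r$. Let $Y$ be the preimage of
$(P,\dots,P)$, a closed subset of the special fibre. We may assume that
$Y\ne\emptyset$.

Let $s_j$ be the pull-back of $s$ by the $j$-th coordinate, and put
$u=1-c\prod(s_j-s_0)$. In a neighbourhood of $Y$, the function $u$ is a
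unit, and it equals $1$ on the special fibre. Put
$\alpha=(\psi,u)\in\Br(L(D))[p]$. We apply (R2) to $\alpha\cup(f)$, and
sum the resulting identities over the closed points of $Y$.

The horizontal divisors contribute $\pm\chi_c(\Div f)$. A vertical
$\Gamma\subset Y$ contributes the sum of all the local invariants of a
Brauer class of the global field $\kappa(\Gamma)$. This sum is zero.

There remain the vertical $\Gamma$ which meet $Y$ without lying in it. For
such $\Gamma$, some coordinate maps $\Gamma$ onto the unique component of
the special fibre of $\cC$ through $P$. Since the break is finite,
$\sigma$ acts non-trivially on the function field of the component of
$\cC'$ through $P'$. So $\cC'\to\cC$ is \'etale at the generic point of
that component. Its generic fibre is $C_{F'}\to C$. Hence $\psi$ is
unramified at $\Gamma$.

On the other hand, $u$ is a principal unit at $\Gamma$. In the
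henselization at $\Gamma$ it is therefore a norm from every unramified
extension. Thus $\alpha$ vanishes in this henselization, and $\Gamma$
contributes zero.
\end{proof}

Suppose that $O,Q_1,\dots,Q_r\in C(L)$ all specialize to $P$, and take
$s_0=s(O)$. Then $\chi_c$ vanishes at every point with a coordinate equal
to $O$, and so
\[
\chi_c\langle Q_1,\dots,Q_r\rangle
=\psi_L\Big(1-c\prod_j\big(s(Q_j)-s(O)\big)\Big). \tag{5.1}
\]

\section{Non-trivial classes at a wild fixed point}

To make (5.1) non-zero, we need points which are far apart when compared
with the conductor of $\psi_L$.

Let $\pi$ be a uniformizer of $F'$. The completed local ring of $\cC'$ at
$P'$ is $R=\cO_{F'}[[t]]$, and $\sigma$ acts on it semilinearly. Write
$\sigma(t)=S(t)$. A bar will denote reduction modulo $\pi$. Thus
$\bar S(t)-t$ has order $m+1$, and $k[[t]]^\sigma=k[[\bar s]]$.

\begin{stmt}{Proposition G}
There are a finite totally ramified extension $L/F$, and a point
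$O\in C(L)$ specializing to $P$, with the following properties.
\begin{enumerate}
\item[(a)] $LF'/L$ is totally ramified of degree $p$ with ramification
break $m$, and $s(O)$ is a uniformizer of $L$.
\item[(b)] Let $L_1/L$ be finite and unramified, with residue field $k_1$.
Let $\gamma$ be a $k_1$-automorphism of $k_1[[t]]$ which commutes with
$\sigma$. Suppose that $\gamma(\bar s)-\bar s$ has leading term
$\beta\bar s^{\,i}$, with $i\le p$. Then there is a point
$Q_\gamma\in C(L_1)$, specializing to $P$, with
\[
s(Q_\gamma)-s(O)\equiv\beta\,s(O)^i\ \bmod\ \fm_{L_1}^{i+1}.
\]
\end{enumerate}
\end{stmt}

\begin{proof}
{\bf Step I: The point $O$.}
Since $\sigma$ is non-trivial on $k[[t]]$, there is an $h\in R$ with
$\sum_i\sigma^i(\bar h)\ne0$. Let $d$ be the order of this power series.
As $\sigma(\pi)/\pi\equiv1\bmod\pi$, we have
$\sum_i\sigma^i(\pi h)=\pi H$, where $\bar H$ has order $d$.

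Put $\delta=(m+1)(p-1)$. Choose an integer $M$ so large that
\[
p(M-1)>2d\qquad\text{and}\qquad e:=pM-d>2\delta+p^2.
\]
Consider the $\sigma$-invariant element $\Psi=\pi H-s^M$ of $R$. Since $s$
is congruent modulo $\pi$ to $t^p$ times a unit,
\[
s^M\in t^{pM}R^*+\pi t^{p(M-1)}R+\pi^2R.
\]
So the $\pi$-adic valuation of the coefficient of $t^l$ in $\Psi$ is at
least $2$ for $l<d$, exactly $1$ for $l=d$, at least $1$ for $d<l<pM$, and
$0$ for $l=pM$. The line through $(d,1)$ and $(pM,0)$ has height less than
$2$ at $l=0$. Hence the segment between these two points is a side of the
Newton polygon of $\Psi$.

Thus $\Psi$ has exactly $e$ zeros of valuation $1/e$, and they are the
roots of one Eisenstein polynomial. Let $\mathfrak p\subset R$ be the
prime ideal it generates. For $z$ in the open unit disc, $S(z)$ has
valuation $1/e$ if and only if $z$ does, because
$S(t)\equiv t\bmod(\pi,t^2)$. Since $\Psi$ is invariant, it follows that
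$\sigma(\mathfrak p)=\mathfrak p$.

The ring $R/\mathfrak p$ is the ring of integers of a totally ramified
extension $L'/F'$ of degree $e$. The image $\varpi$ of $t$ is a
uniformizer, and $\cO_{L'}/\pi=k[t]/(t^e)$. The automorphism $\sigma$ acts
on $L'$ with order $p$. Let $L$ be its fixed field, so that
$L'=L\otimes_FF'$. Since $e>m+1$, the element $\sigma(\varpi)-\varpi$ has
valuation $m+1$ in $L'$. So $L'/L$ has break $m$, and its different is
$\fm_{L'}^\delta$.

The map $R\to\cO_{L'}$ is $\sigma$-equivariant. The $L'$-point of $C_{F'}$
which it defines therefore descends to a point $O\in C(L)$. Finally,
$s(O)=N_{L'/L}(\varpi)$ is a uniformizer of $L$. This proves (a).

\medskip
\noindent{\bf Step II: The points $Q_\gamma$.}
All the objects above are compatible with unramified base change, so we may
assume that $L_1=L$. A continuous $\cO_{F'}$-algebra homomorphism
$R\to\cO_{L'}$ is determined by the image $z\in\fm_{L'}$ of $t$.
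Conjugation by $\sigma$ acts on these homomorphisms through
\[
\varphi(z)=\sigma^{-1}(S(z)).
\]
So $\varphi^p=\mathrm{id}$. As in Step I, each fixed point of $\varphi$
gives a point of $C(L)$ specializing to $P$.

Lift $\gamma(t)$ to a power series $g\in tR$. Since $\gamma$ commutes with
$\sigma$, we have $\bar g(\bar S(t))=\bar S(\bar g(t))$. Hence
\[
\sigma(g(\varpi))\equiv g(S(\varpi))\equiv S(g(\varpi))\ \bmod\ \pi.
\]
In other words, $g(\varpi)$ is fixed by $\varphi$ modulo $\varpi^e$. As
$e>2\delta$, Lemma A.1 of the Appendix gives a true fixed point
$z\equiv g(\varpi)\bmod\varpi^{e-\delta}$. For the corresponding point
$Q_\gamma$ we have
\[
s(Q_\gamma)-s(O)\equiv(\gamma(\bar s)-\bar s)(\varpi)\ \bmod\
\varpi^{e-\delta}.
\]
The leading term on the right is $\beta s(O)^i$. Its valuation in $L'$ is
$pi\le p^2<e-\delta$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem C]
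By Artin--Schreier theory, $m$ is prime to $p$. Moreover, after a finite
unramified extension of $F$, we may assume that $\mu_m\subset k$ and that
\[
k((t))=k((X))(Y),\qquad Y^p-Y=X^{-m},\qquad\sigma(Y)=Y+1,
\]
where $X$ is a uniformizer of $k((\bar s))$ (\cite{Se2}, chapter IV, \S2,
Exercise 5). Take $L$ and $O$ as in Proposition G, and use $O$ as the base
point.

Recall that if a cyclic extension of degree $p$ of a local field has break
$\mu$, then its character is trivial on $1+\fm^{\mu+1}$ but not on
$1+\fm^\mu$ (\cite{Se2}, chapter V, \S3).

\medskip
(a) Choose $\zeta\ne1$ in $\mu_m$. The automorphism $X\mapsto\zeta X$,
$Y\mapsto Y$ commutes with $\sigma$. By Proposition G, it gives a point
$Q\in C(L)$ such that $s(Q)-s(O)$ is a uniformizer of $L$.

Let $L_1/L$ be finite and tame, with ramification index $e_1$. Then
$L_1F'/L_1$ has break $e_1m$. Let $c$ run over $\fm_{L_1}^{e_1(m-r)}$,
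which lies in $\fm_{L_1}$ because $r<m$. The element $1-c(s(Q)-s(O))^r$
then runs over all of $1+\fm_{L_1}^{e_1m}$. By (5.1), some $\chi_c$ is
non-zero on $\langle Q,\dots,Q\rangle$. So this symbol is not divisible by
$p$ over $L_1$. Infinite tame extensions follow by passing to the limit.

\medskip
(b) Put $l=\lfloor m/p\rfloor$ and $j=m-pl$. The hypothesis says that
$l\ge1$ and $r+j<m$. Also $1\le j\le p-1$. Let $L_1/L$ be finite and
unramified, with residue field $k_1$. For $b\in k_1^*$, the formulas
\[
\gamma_b(Y)=Y+bX^{-l},\qquad
\gamma_b(X)=X\big(1+b^pX^{j}-bX^{m-l}\big)^{-1/m}
\]
preserve the equation $Y^p-Y=X^{-m}$. They define an automorphism of
$k_1[[t]]$ commuting with $\sigma$. The series $\gamma_b(\bar s)-\bar s$
has leading term $\beta_0b^p\bar s^{\,j+1}$, where $\beta_0\in k^*$ does
not depend on $b$.

Let $Q_b$ be the point given by Proposition G, and put
\[
y_b=\langle Q_b,Q,\dots,Q\rangle,\qquad
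\Pi_b=\big(s(Q_b)-s(O)\big)\big(s(Q)-s(O)\big)^{r-1}.
\]
Each $\Pi_b$ has valuation $r+j$, and so does $\Pi_b-\Pi_{b'}$ for
$b\ne b'$. For $c\in\fm_{L_1}^{m-r-j}\subset\fm_{L_1}$, formula (5.1)
gives
\[
\chi_c(y_b-y_{b'})=\psi_{L_1}\Big(\frac{1-c\Pi_b}{1-c\Pi_{b'}}\Big)
=\psi_{L_1}\big(1-c(\Pi_b-\Pi_{b'})\big).
\]
This is non-zero for a suitable $c$. The same argument applies to the same
points over every finite unramified extension of $L_1$. So the $y_b$ are
pairwise distinct in $T^r_{L^{\nr}}(C)/p$. As $k_1$ may be taken
arbitrarily large, this group is infinite.
\end{proof}

\section{Remarks on the case of multiplicative reduction}

For comparison, we describe a softer source of non-divisible classes. It
resembles the $2$-torsion classes on real elliptic curves with two
components, which are mentioned in \cite{MR}.

Let $E$ be an elliptic curve over a $p$-adic field $F$, with {\it
non-split} multiplicative reduction of type $I_2$. The special fibre of
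its minimal regular model $\mathcal E$ has two components $\Gamma_0$ and
$\Gamma_1$, meeting in one closed point of degree two. Say $O$ specializes
to $\Gamma_0$, and choose $Q\in E(F)$ specializing to $\Gamma_1$.

\begin{stmt}{Proposition 7.1}
For every $r\ge1$, the symbol $\langle Q,\dots,Q\rangle$ is not divisible
by $2$ in $T^r_F(E)$.
\end{stmt}

\begin{proof}
Attach to a zero-cycle the parity of the degree of the part of it which
specializes to $\Gamma_1^r$. Our symbol has parity $1$, so it suffices to
show that the parity respects rational equivalence.

Let $D$ and $f$ be as in 1.3, and let $\cD$ map to $\mathcal E^r$. Let $Y$
be the preimage of $\Gamma_1^r$. Apply (R1) to $\{\pi_F,f\}$, with $\pi_F$
a uniformizer of $F$, and take the degree of the part supported on $Y$.
The horizontal divisors contribute the degree in question. A vertical
$\Gamma\subset Y$ contributes zero. For any other vertical $\Gamma$, some
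coordinate maps $\Gamma$ into $\Gamma_0$, and hence maps $\Gamma\cap Y$
into $\Gamma_0\cap\Gamma_1$. So all the points of $\Gamma\cap Y$ have even
degree.
\end{proof}

These classes exist only because Frobenius permutes the nodes of the
special fibre. Over the unramified quadratic extension the reduction is
split, and $T^r(E)$ becomes divisible for $r\ge3$ (\cite{RS}, \cite{Y}).
By contrast, the classes of Theorems A and C occur even with potentially
good reduction, and they persist over the maximal tame extension.

\section*{Appendix}

Here is the form of Newton's method used in section 6. Let $L'/L$ be a
cyclic extension of $p$-adic fields of degree $p$, with generator $\sigma$
and different $\fm_{L'}^\delta$. Let $v$ be the normalized valuation of
$L'$.

\begin{stmt}{Lemma A.1}
Let $S\in\cO_{L'}[[t]]$ with $S(0)\in\fm_{L'}$. Suppose that the map
$\varphi(z)=\sigma^{-1}(S(z))$ on $\fm_{L'}$ satisfies
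$\varphi^p=\mathrm{id}$. If $v(\varphi(z)-z)\ge e>2\delta$, then $\varphi$
has a fixed point $z'$ with $v(z'-z)\ge e-\delta$.
\end{stmt}

\begin{proof}
Put $A(x)=\sigma^{-1}(S'(z)x)$. For $x\in\fm_{L'}$ we have
\[
\varphi(z+x)\equiv\varphi(z)+A(x)\ \bmod\ \fm_{L'}^{2v(x)}. \tag{A.2}
\]
Let $\varepsilon_i=\varphi^i(z)-z$, so that
$\varepsilon_0=\varepsilon_p=0$. By (A.2) and induction,
$v(\varepsilon_i)\ge e$ and
\[
A(\varepsilon_i)\equiv\varepsilon_{i+1}-\varepsilon_1\ \bmod\
\fm_{L'}^{2e}.
\]

Choose $\vartheta\in L'$ with $\Tr_{L'/L}(\vartheta)=1$ and
$v(\vartheta)\ge-\delta$. Put
\[
x=\sum_{i=0}^{p-1}\sigma^{-i}(\vartheta)\,\varepsilon_i.
\]
Then $v(x)\ge e-\delta$. Since $A$ is $\sigma^{-1}$-semilinear,
\[
A(x)\equiv\sum_{i=0}^{p-1}\sigma^{-i-1}(\vartheta)
(\varepsilon_{i+1}-\varepsilon_1)=x-\varepsilon_1\ \bmod\
\fm_{L'}^{2e-\delta}.
\]
By (A.2) again,
\[
v\big(\varphi(z+x)-(z+x)\big)\ge2e-2\delta>e.
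\]
Repeat the construction with $z+x$ in place of $z$. The corrections tend
to zero, and the limit is the required fixed point.
\end{proof}

\begin{thebibliography}{MR}

\bibitem[A]{A} N.~Aoki, {\it On some arithmetic problems related to the
Hodge cycles on the Fermat varieties}, Math. Ann. {\bf 266} (1983), 23--54.

\bibitem[CT]{CT} J.-L.~Colliot-Th\'el\`ene, {\it L'arithm\'etique du groupe
de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux {\bf 7} (1995),
51--73.

\bibitem[EW]{EW} H.~Esnault and O.~Wittenberg, {\it On the cycle class map
for zero-cycles over local fields}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49}
(2016), 483--520.

\bibitem[G]{G} E.~Gazaki, {\it On a filtration of $CH_0$ for an abelian
variety}, Compos. Math. {\bf 151} (2015), 435--460.

\bibitem[GL]{GL} E.~Gazaki and I.~Leal, {\it Zero cycles on a product of
elliptic curves over a $p$-adic field}, Int. Math. Res. Not. (2022),
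10586--10625.

\bibitem[H1]{H1} T.~Hiranouchi, {\it Milnor $K$-groups attached to elliptic
curves over a $p$-adic field}, Funct. Approx. Comment. Math. {\bf 54}
(2016), 39--55.

\bibitem[H2]{H2} T.~Hiranouchi, {\it On the Galois symbol map for the
self-product of an elliptic curve with good supersingular reduction},
arXiv:2612.13266.

\bibitem[K1]{K1} K.~Kato, {\it Milnor $K$-theory and the Chow group of zero
cycles}, Contemp. Math. {\bf 55} (1986), 241--253.

\bibitem[K2]{K2} K.~Kato, {\it A Hasse principle for two dimensional global
fields}, J. reine angew. Math. {\bf 366} (1986), 142--183.

\bibitem[Li]{Li} J.~Lipman, {\it Desingularization of two-dimensional
schemes}, Ann. of Math. {\bf 107} (1978), 151--207.

\bibitem[MR]{MR} J.~Murre and D.~Ramakrishnan, {\it Local Galois symbols on
$E\times E$}, in: Motives and Algebraic Cycles, Fields Inst. Commun.
{\bf 56} (2009), 257--291.

\bibitem[PS]{PS} R.~Parimala and V.~Suresh, {\it Zero-cycles on quadric
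fibrations: finiteness theorems and the cycle map}, Invent. Math. {\bf 122}
(1995), 83--117.

\bibitem[RS]{RS} W.~Raskind and M.~Spiess, {\it Milnor $K$-groups and
zero-cycles on products of curves over $p$-adic fields}, Compositio Math.
{\bf 121} (2000), 1--33.

\bibitem[SC]{SC} S.~Savchev and F.~Chen, {\it Long zero-free sequences in
finite cyclic groups}, Discrete Math. {\bf 307} (2007), 2671--2679.

\bibitem[Se1]{Se1} J.-P.~Serre, {\it Algebraic Groups and Class Fields},
Grad. Texts in Math. {\bf 117}, Springer, 1988.

\bibitem[Se2]{Se2} J.-P.~Serre, {\it Local Fields}, Grad. Texts in Math.
{\bf 67}, Springer, 1979.

\bibitem[ST]{ST} J.-P.~Serre and J.~Tate, {\it Good reduction of abelian
varieties}, Ann. of Math. {\bf 88} (1968), 492--517.

\bibitem[Sh]{Sh} T.~Shioda, {\it The Hodge conjecture for Fermat
varieties}, Math. Ann. {\bf 245} (1979), 175--184.

\bibitem[So]{So} M.~Somekawa, {\it On Milnor $K$-groups attached to
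semi-abelian varieties}, $K$-Theory {\bf 4} (1990), 105--119.

\bibitem[SY]{SY} M.~Spiess and T.~Yamazaki, {\it A counterexample to
generalizations of the Milnor--Bloch--Kato conjecture}, J. $K$-Theory
{\bf 4} (2009), 77--90.

\bibitem[Y]{Y} T.~Yamazaki, {\it On Chow and Brauer groups of a product of
Mumford curves}, Math. Ann. {\bf 333} (2005), 549--567.

\end{thebibliography}

\end{document}
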